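\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\AA{\mathbb{A}}\def\PP{\mathbb{P}}\def\GG{\mathbb{G}}
\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\FF{\mathbb{F}}\def\CC{\mathbb{C}}
\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}\def\fU{\mathfrak{U}}
\def\ba{\mathbf{a}}\def\bd{\mathbf{d}}\def\be{\mathbf{e}}\def\bm{\mathbf{m}}
\def\Aut{\operatorname{Aut}}\def\Def{\operatorname{Def}}\def\Conf{\operatorname{Conf}}
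\def\Sub{\mathrm{Sub}}\def\ev{\mathrm{ev}}\def\ini{\operatorname{in}}
\def\pD{{}^{\mathrm p}\!D}\def\RG{R\Gamma_{c}}

\begin{document}
\title[Bhargava's conjecture in degrees $p$ and $p+1$]
{Bhargava's conjecture over $\FF_q(t)$ in the wild degrees $p$ and $p+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Bhargava's conjecture on the number of $S_n$-extensions of $\FF_q(t)$
for $n=p$ and $n=p+1$, where $p$ is any odd prime and $q$ is a large power of $p$.
The proof compares the cohomology of Hurwitz spaces in characteristics $p$ and
zero, at a prime of bad reduction.
\end{abstract}
\maketitle

\section{Introduction}

This article shows, in infinitely many degrees, that the mass formulas for wildly
ramified local fields govern the number of global fields. For a local field with
residue field $\FF_q$, Bhargava \cite{Bha} derived from Serre's formula \cite{Ser78}
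the identity
\begin{equation}\label{eq:mass}
\sum_{E}\frac{q^{-\bd_E}}{|\Aut(E)|}=M_n(q^{-1}),\qquad
M_n(T):=\sum_{j=0}^{n-1}P(n,n-j)T^{j}.
\end{equation}
The sum is over \'etale algebras of degree $n$ up to isomorphism, $\bd_E$ is the
discriminant exponent, and $P(n,i)$ counts partitions of $n$ with $i$ parts. He
conjectured that these masses are the local factors in the count of $S_n$-fields.
To state this over $\FF_q(t)$, let $N_n(b)$ be the number of isomorphism classes of
separable extensions of degree $n\ge3$ whose Galois closure has group $S_n$ and
whose discriminant divisor on $\PP^1$ has degree $b$. The integer $b$ is always even,
and the conjecture reads
\begin{equation}\label{eq:conj}
N_n(b)\sim c_n(q)\,q^{b},\qquad
c_n(q):=\frac{q}{q-1}\prod_{v}(1-q_v^{-1})M_n(q_v^{-1}),
\end{equation}
where $v$ runs over all places and $q_v=q^{\deg v}$.

For $n\le5$, rings of rank $n$ can be parametrized, and Bhargava, Shankar and Wang
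\cite{BSW} used this to prove the conjecture over every global field. For general $n$,
Landesman and Levy \cite{LL} proved \eqref{eq:conj}, with the main term in a different
form, when $q$ is large and \emph{the characteristic $p$ exceeds $n$}; see \cite{Ma}
for error terms. Following Ellenberg, Venkatesh and Westerland \cite{EVW}, they compute
homology of complex Hurwitz spaces and carry it to characteristic $p$ by good reduction.

For $p>n$ every extension is tame, and \eqref{eq:mass} is elementary. For $p\le n$, every
place has infinitely many extensions of degree $n$. Krasner \cite{Kra} counted them, and
Yasuda \cite{Yas} computed the classes of their moduli spaces and lifted \eqref{eq:mass}
to the Grothendieck ring of varieties. Thus local extensions vary in families in
characteristic $p$, are rigid in characteristic zero, and have the same motivic mass in
both cases. We ask for the global counterpart. The difficulty is that Hurwitz spaces have
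bad reduction at $p\le n$ (see \cite{Ful,BW,Hip}); even their irreducibility was proved
only recently \cite{CHT}. There are wild counts for groups of other kinds, such as certain
$p$-groups \cite{GS}, but as far as we know, no case of \eqref{eq:conj} with $n\ge6$ and
$p\le n$ has been established.

\begin{thm}[Theorem \ref{thm:count}]\label{thm:A}
Let $p$ be an odd prime and let $n\in\{p,p+1\}$. There are $\epsilon>0$ and $q_0$,
depending only on $p$, such that for every power $q\ge q_0$ of $p$ and for even $b$,
\[
N_n(b)=c_n(q)\,q^{b}+O_q(q^{(1-\epsilon)b}).
\]
\end{thm}

Moreover, each wild term of \eqref{eq:mass} has a global meaning. Let $N_n(b,E)$ count
those extensions whose completion at $\infty$ is isomorphic to $E$.

\begin{thm}[Theorem \ref{thm:local}]\label{thm:B}
In the same situation, for every wildly ramified \'etale algebra $E$ of degree $n$ over
$\FF_q(\!(1/t)\!)$,
\[
\frac{N_n(b,E)}{N_n(b)}=\frac{1}{M_n(q^{-1})}\cdot\frac{q^{-\bd_E}}{|\Aut(E)|}
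+O_{q,E}(q^{-\epsilon b}).
\]
\end{thm}

The main step is geometric. Let $\cH_b$ be the stack of separable degree-$n$ covers of
$\PP^1$ by smooth, possibly disconnected, curves with discriminant of degree $b$. All
ramification is allowed. It is smooth over $\ZZ$ of relative dimension $b$.

\begin{thm}[Theorem \ref{thm:comparison}]\label{thm:C}
Let $p$ and $n$ be as above. There is $\epsilon>0$ such that, for large $b$, the
specialization map
\[
H^j_c(\cH_{b,\overline{\FF}_p},\QQ_\ell)\to H^j_c(\cH_{b,\overline{\QQ}_p},\QQ_\ell)
\]
is bijective for every $j>(2-\epsilon)b$.
\end{thm}

We do not prove \eqref{eq:conj} for $n\ge p+2$; Remark \ref{rem:limit} explains the obstacle.

Here is the plan of the proof of Theorem \ref{thm:C}. We fix the ramification indices over
$\infty$ and allow the curve to be singular elsewhere. Scaling $t$ contracts the resulting
space, as in Pinkham's theory of graded deformations \cite{Pin}. Hence the difference between
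the two characteristics is the cohomology of nearby cycles along the singular curves. Curves
that are very singular or inseparable have a small image in a space of characteristic
polynomials, so they contribute only in low degrees. This use of vanishing cycles with small
support follows Katz \cite{Kat} and Sawin \cite{Saw}. The other singular curves may have small
codimension, and their contribution has to cancel. We show by hyperbolic localization
\cite{Bra,Ric} that the nearby cycles of a singular fiber vanish after integration over all
jets of the normalized cover at that fiber. We then show, by contracting with respect to that
fiber, that these jets are cohomologically equidistributed among global covers. The two
statements together give the cancellation. Theorem \ref{thm:A} follows by inserting the
characteristic zero computation of \cite{LL}.

Throughout, $p$ is an odd prime, $\ell\ne p$ is a prime, $k=\overline{\FF}_p$, $W$ is the ring
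of Witt vectors of $k$, and $\bar\eta$ is a geometric generic point of $\operatorname{Spec}W$.
The degree $n$ is arbitrary in Sections \ref{sec:covers}--\ref{sec:sub} unless stated otherwise,
and $n\in\{p,p+1\}$ afterwards. Complexes are constructible with $\QQ_\ell$-coefficients, and
Tate twists are omitted. An \emph{affine bundle} is a composite of torsors under vector bundles.
We put $\tau=1/t$. The letter $\kappa$ denotes positive constants depending only on $n$, not
always the same.

\section{Covers}\label{sec:covers}

A \emph{curve} over a scheme $S$ is a flat proper family whose geometric fibers are reduced and
of pure dimension one. They need not be connected.

\begin{defn}
A \emph{cover} of degree $n$ and \emph{level} $b$ is a curve $C$ with a finite locally free
morphism $f\colon C\to\PP^1_S$ of degree $n$ such that $f_*\cO_C$ has degree $-b/2$. It is
\emph{separable} if $f$ is generically \'etale on each geometric fiber. In that case $b$ is the
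degree of the discriminant.
\end{defn}

Over a field, reducedness gives $f_*\cO_C\cong\bigoplus\cO(-m_i)$ with $0\le m_i\le b/2$. Hence
covers of given degree and level form an algebraic stack of finite type, and
\begin{equation}\label{eq:H1}
H^1(C,f^*\cO(c))=0\qquad(c\ge b/2).
\end{equation}
The degree of an inseparable component is divisible by $p$. This gives the following lemma,
which is the reason for our hypothesis on $n$.

\begin{lem}\label{lem:insep}
Let $n\in\{p,p+1\}$. The normalization of an inseparable cover over an algebraically closed field
is the Frobenius map of $\PP^1$, together with one trivial sheet if $n=p+1$. In particular, smooth
covers of level $b>2n$ are separable.
\end{lem}

For a separable cover over $k$ and $x\in\PP^1(k)$, let $\Def_x$ be the functor of deformations,
over artinian $W$-algebras, of the finite flat algebra $f_*\cO_C\otimes\widehat\cO_{\PP^1,x}$. It
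is pro-representable, because there are no infinitesimal automorphisms.

\begin{lem}\label{lem:def}
The deformation functor of a separable cover is the product of the $\Def_x$ over its branch
points. Moreover:
\begin{enumerate}
\item $\Def_x$ is formally smooth over the product of the deformation functors of the singular
points of $C$ above $x$.
\item Let $P_1,\dots,P_r$ be smooth points with local coordinates $u_i$ given modulo $u_i^N$, and
deform these data along with the cover. The map that records the expansions of $f$ in the $u_i$
modulo $u_i^N$, and the points of $\Def_x$ for $x\notin\{f(P_i)\}$, is formally smooth.
\end{enumerate}
\end{lem}

\begin{proof}
\'Etale algebras deform uniquely, so the first assertion follows by formal patching. A point of
$\Def_x$ consists of deformations of the complete local rings of $C$ above $x$, with a lift to each
of them of a local parameter of $\PP^1$ at $x$. These lifts are arbitrary, which gives (1) and (2).
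\end{proof}

In particular $\cH_b$ is smooth. Its relative dimension is the length $b$ of $f^*T_{\PP^1}/T_C$.

\begin{defn}
Let $\be=(e_1,\dots,e_r)$ be a partition of $n$. A \emph{framing of type $\be$} of a cover consists
of disjoint sections $P_i$ of the smooth locus of $C$ with $f^*\infty=\sum e_iP_i$, and generators
$\xi_i$ of their conormal bundles such that $\xi_i^{e_i}$ is the leading term of $\tau$ at $P_i$.
\end{defn}

Framings are permuted by the finite flat group scheme generated by $\prod\mu_{e_i}$ and the
permutations of indices with equal $e_i$. Let $\cM_{b,\be}$ be the quotient of the stack of framed
covers of level $b$ by this group. It is universally homeomorphic to the locally closed locus of
covers that are smooth over $\infty$ with ramification indices $e_i$. Let
$\cH_{b,\be}\subset\cM_{b,\be}$ be the open substack of smooth separable covers. By Lemma
\ref{lem:def}(2), it is smooth of relative dimension $b-n+r$, also when $p$ divides some $e_i$.

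For a cover over an algebraically closed field with normalization $\widetilde C$, let $\delta_x$ be
the length of $\cO_{\widetilde C}/\cO_C$ above $x$, and let $\delta=\sum_x\delta_x$. The level of
$\widetilde C$ is $b-2\delta$.

\begin{lem}\label{lem:delta}
In the stack of separable covers, the locus $\delta\ge h$ is closed. The locus $\delta=h$ is
universally homeomorphic to the stack of smooth separable covers $\widetilde C$ of level $b-2h$ with
an $\cO_{\PP^1}$-subalgebra of colength $h$ in $\cO_{\widetilde C}$.
\end{lem}

\begin{proof}
An algebra containing $f_*\cO_C$ with colength $h$ lies in the trace dual of $f_*\cO_C$. Such algebras
therefore form a closed subscheme of a relative Quot scheme. Its image is the locus $\delta\ge h$, and
over a point with $\delta=h$ its only point is the normalization.
\end{proof}

\section{Nearby cycles}

We write $\cF\in\pD^{\le a}$ if the $i$-th cohomology sheaf of $\cF$ has support of dimension at most
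$a-i$ for all $i$. This property survives restriction to locally closed subsets and extension by zero.
It implies
\begin{equation}\label{eq:perv}
\RG(Z,\cF)\in D^{\le a+\dim Z}
\end{equation}
for locally closed $Z$. A direct image with compact supports raises $a$ by at most the dimension of the
fibers \cite[4.2.4]{BBD}.

Let $\Psi$ be the nearby cycles functor over $W$. It commutes with proper direct images. It preserves
$\pD^{\le a}$ and commutes with external tensor products \cite[\S4]{Ill}. By smooth base change and
Popescu's theorem, it commutes with pullback along regular morphisms, for example completions of
excellent schemes. We also need the following consequence of Braden's theorem.

\begin{thm}[{Richarz \cite[Corollary in the Introduction]{Ric}}]\label{thm:Ric}
Let $\GG_m$ act on a separated algebraic space $X$ of finite type over $W$. Let $\iota\colon X^+\to X$
be the space of points having a limit as $\lambda\to0$, and let $\alpha\colon X^+\to X^{\GG_m}$ be the
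limit map. For an equivariant complex $\cF$ on the generic fiber, the natural map
$\alpha_!\iota^*\Psi\cF\to\Psi\alpha_!\iota^*\cF$ is an isomorphism.
\end{thm}

The linearizability assumed in \cite{Ric} is automatic \cite{AHR}. The theorem is stated there for
torsion coefficients. Our complexes come from equivariant $\ZZ_\ell$-complexes, so we may pass to the limit.

For a curve over a base $S$ over $W$, we write $j_!$ for the extension by zero of $\QQ_\ell$ from the open
part of the generic fiber of $S$ over which the curve is smooth.

\begin{defn}
Let $\fU$ be the algebraic stack of all curves over $W$, and put $\nu:=\Psi j_!$ on $\fU_k$. For a curve $C$
over a base over $k$, the pullback of $\nu$ is denoted by $\nu_C$, or again by $\nu$.
\end{defn}

Call a curve over $S$ \emph{versal} at $s\in S(k)$ if the formal neighborhood of $s$ is formally smooth over
the product of the deformation functors of the singular points of the fiber at $s$.

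\begin{lem}\label{lem:versal}
If $S$ is excellent and the curve is versal at $s$, then the base change map $\nu\to\Psi j_!$ on $S_k$ is an
isomorphism at $s$.
\end{lem}

\begin{proof}
Smooth locally, $S\to\fU$ factors through a smooth chart $U$ of $\fU$. The curve over $U$ is versal, since curves
have no local-to-global obstructions. So the complete local rings of $U$ and $S$ are, compatibly, power series
rings over the miniversal deformation ring $B$ of the singular points. On both, $j_!$ is pulled back from
$\operatorname{Spec}B$. By regular base change, both stalks equal the one computed on $\operatorname{Spec}B$.
\end{proof}

By Lemma \ref{lem:def}(1), this applies at separable points of $\cM_{b,\be}$, of the stack of framed covers, and
of anything smooth over them.

\section{The space of framed covers}\label{sec:framed}

We now add functions to a framed cover so that the moduli space becomes proper over an affine space. Fix $b$,
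$\be$ and a positive integer $c\ge b/2$.

Consider nonzero vectors $a\in W^r$ whose entries are units or zero. We say that $a$ \emph{separates} the index
$i$ if $a_i$ is a unit, and $a_i^{e_i}-a_j^{e_i}$ is a unit for all $j\ne i$ with $e_j=e_i$. A nonempty finite set
$\ba$ of such vectors is \emph{admissible} if every index is separated by a member of $\ba$, except possibly one
index with $e_i=1$. It is \emph{homogeneous} if, for each $a\in\ba$, the $e_i$ with $a_i\ne0$ have a common value
$e(a)$. Every $\be$ has an admissible singleton, and also an admissible homogeneous set. For $\be=(p)$ and
$\be=(p,1)$, the singletons $\{(1)\}$ and $\{(1,0)\}$ are both admissible and homogeneous.

\begin{defn}
For admissible $\ba$, let $X=X_{\ba}$ be the stack over $W$ of framed covers of level $b$ and type $\be$ with
functions $y_a$ $(a\in\ba)$ on $f^{-1}(\AA^1)$ such that $z_a:=y_a/t^c$ has at most a simple pole at $P_i$, with
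polar part $a_i/\xi_i$. Let $\pi\colon X\to A$ be the map to an affine space given by the coefficients of the
characteristic polynomials of the $y_a$.
\end{defn}

By \eqref{eq:H1}, $X$ is an affine bundle of rank $|\ba|\,(n(c+1)-b/2)$ over the stack of framed covers. At each
$P_i$, some $1/z_a$ or $\tau$ is a local coordinate. Hence there are no automorphisms, and $X$ is an algebraic space
of finite type. Writing multiplication by $z_a$ in the basis of powers of a local coordinate, we see that its
characteristic polynomial on the branch at $P_j$ has the form
\begin{equation}\label{eq:char}
\chi_j(Z)=Z^{e_j}+\beta_1Z^{e_j-1}+\dots+\beta_{e_j}-a_j^{e_j}\tau^{-1},
\end{equation}
where the $\beta_i$ are power series in $\tau$.

\begin{prop}\label{prop:proper}
The morphism $\pi$ is proper. If $\ba$ is a singleton, then $X$ is quasi-projective, and the image in $A$ of a
geometric point determines its normalization together with the framing and the function.
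\end{prop}

\begin{proof}
Let $V$ be a complete discrete valuation ring over $W$ with uniformizer $\varpi$ and fraction field $K$. Take a
$K$-point of $X$ whose characteristic polynomials have coefficients in $V[t]$.

\textbf{The branches are defined over $V$.} Suppose that $a$ separates $i$, and put $w=1/z_a$. Let $s$ be the number of
nonzero $a_j$. By \eqref{eq:char}, $\tau^sw^n\prod_j\chi_j(1/w)$ is a polynomial in $\tau$ and $w$ over $V$. Substitute
$\tau=w^{e_i}\theta$ and divide by the largest possible power of $w$. At $w=0$ the result is a unit times a power of
$\theta$ times $\prod(\theta-a_j^{e_i})$, the product being over the $j$ with $e_j=e_i$ and $a_j\ne0$. Its root
$a_i^{e_i}$ is simple modulo $\varpi$. By Hensel's lemma, the expansion of $\tau$ at $P_i$ lies in
$w^{e_i}V[[w]]^\times$. Put $B_i:=V[[w]]$. For an index that is not separated, put $B_i:=V[[\tau]]$. In both cases $B_i$
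is free of rank $e_i$ over $V[[\tau]]$.

\textbf{The functions generate $B:=\prod B_i[t]$.} If $a$ separates $i$, then $\chi_i$ is an irreducible factor of
multiplicity one of $\prod\chi_j$. So $y_a$ generates over $K(t)$ the function field of the component through $P_i$.
Every $y_{a'}$ therefore lies in the fraction field of $B_i$, and, being integral over $V[t]$, in $B_i[t]$. For an index
that is not separated, the same follows by taking traces. Let $R_0$ be the $V[t]$-algebra generated by the $y_a$. We get a map
\[
R_0\otimes_{V[t]}V(\!(\tau)\!)\to B,
\]
which is surjective onto each factor. If $a$ separates $i$, then $\chi_i(z_a)$ is zero in the $i$-th factor. In every other
factor its leading Laurent coefficient is a unit by \eqref{eq:char}, so it is invertible there. Hence the map is surjective,
and by comparing ranks it is bijective.

\textbf{Extending the cover.} It follows that the localization of $R_0$ at the prime $(\varpi)$ of $V[t]$ is regular with
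reduced special fiber. Let $\cA$ be the sheaf on $\PP^1_V$ of sections of $f_*\cO_{C_K}$ lying in this localization. It is a
reflexive, hence locally free, sheaf of algebras. Its completion along $\infty$ agrees with $\prod B_i$ in codimension one,
hence everywhere. The special fiber of $\operatorname{Spec}\cA$ is thus Cohen--Macaulay and smooth over $\infty$, so it is
geometrically reduced. The framing and the functions extend, and we obtain a $V$-point. Any extension is reflexive and is normal
at the generic points of its special fiber, so it is this one. Thus $\pi$ is proper.

Now let $\ba$ be a singleton with function $y$. The second step, carried out over a field, shows that $y$ generates the total
ring of fractions of $C$. So its characteristic polynomial determines $(\widetilde C,y)$, and $y$ determines the framing. The
dual of
\[
(1,y,\dots,y^{n-1})\colon\bigoplus_{i=0}^{n-1}\cO(-i(c+1))\to f_*\cO_C
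\]
is a point of a Quot scheme $Q$. The map $X\to A\times Q$ is proper and injective on geometric points, hence finite.
\end{proof}

Suppose that $\ba$ is homogeneous, and put $e^*=\prod e_i$. We let $\lambda\in\GG_m$ act on $X$ by
\begin{equation}\label{eq:action}
(t,\ \xi_i,\ z_a)\mapsto(\lambda^{e^*}t,\ \lambda^{-e^*/e_i}\xi_i,\ \lambda^{e^*/e(a)}z_a).
\end{equation}
By \eqref{eq:char}, the coefficients of negative weight vanish on $X$ and those of weight zero are constant. We discard them.
Then \emph{$A$ is a vector space with positive weights}, and its origin corresponds to the polynomials
\begin{equation}\label{eq:vertex}
\prod_j\bigl(Z^{e_j}-a_j^{e_j}t\bigr)\qquad(a\in\ba)
\end{equation}
for the $z_a$.

\begin{lem}\label{lem:small}
Let $n\in\{p,p+1\}$, let $\ba$ be a singleton, and put $d_X:=b/2+nc+r$, the relative dimension of the locus of smooth separable
covers in $X$. For $h\le b/2$, the points of $X_k$ that are inseparable or have $\delta\ge h$ form the preimage of a closed subset
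of $A_k$ of dimension at most $d_X-h$.
\end{lem}

\begin{proof}
The set is closed by Lemma \ref{lem:delta}. By Proposition \ref{prop:proper}, it is the preimage of its image, and the image is
closed. A separable point with $\delta=h'$ has the same characteristic polynomial as its normalization. The normalizations, with
their functions, have level $b-2h'$ and so form a family of dimension $d_X-h'$. By Lemma \ref{lem:insep}, inseparable points have
only one possible framed normalization, of level $2(n-r)$. On it the function depends on $nc+r=d_X-b/2$ parameters.
\end{proof}

\begin{cor}\label{cor:cone}
Let $n\in\{p,p+1\}$.
\begin{enumerate}
\item The natural map $\RG(\cM_{b,\be,k},\Psi j_!)\to\RG(\cH_{b,\be,\bar\eta},\QQ_\ell)$ is an isomorphism.
\item For $h\le b/2$, let $Z_{\ge h}\subset\cM_{b,\be,k}$ be the locus of covers that are inseparable or have $\delta\ge h$. Then
$\RG(Z_{\ge h},\Psi j_!)\in D^{\le 2b-h}$.
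\end{enumerate}
\end{cor}

\begin{proof}
The map $\rho\colon X\to\cM_{b,\be}$ is an affine bundle, say of rank $s$, followed by a finite locally free surjection. By the trace
map, $j_![-2s]$ is a direct summand of $\rho_!j_!$. Also $\rho_!\Psi j_!=\Psi\rho_!j_!$. So both assertions follow from the
corresponding ones on $X$, for any admissible $\ba$.

For (1), take $\ba$ homogeneous and apply Theorem \ref{thm:Ric} to $\pi_*j_!$ on $A$. Here every point tends to the origin, and
$\Psi$ commutes with $\pi_*$.

For (2), take a singleton. Then $\pi$ is injective on smooth covers, so $\pi_*\Psi j_!=\Psi\pi_*j_!\in\pD^{\le d_X}$. By
\eqref{eq:perv} and Lemma \ref{lem:small}, the cohomology on $X$ lies in degrees at most $2d_X-h$. Finally $d_X-s\le b$.
\end{proof}

\section{The space of subalgebras}\label{sec:sub}

Fix $\be$ and an integer $N>n$. The \emph{space of jets} is the affine space
\[
J:=\bigl\{(u_i^{e_i}+\text{terms of higher order})_{i}\bigr\}\subset\prod_{i=1}^rk[u_i]/(u_i^N).
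\]
It plays the role of the space of Eisenstein polynomials in \cite{Ser78,Yas}. Let $1\le h\le N/2$, and let $\Sub$ be the projective
variety of unital subalgebras of codimension $h$ in $\prod k[u_i]/(u_i^N)$. Such varieties were introduced by Ishii \cite{Ish}. The
conductor of a curve singularity has colength at most twice its $\delta$-invariant \cite[IV.11]{Ser88}. So $\Sub$ parametrizes all
closed subalgebras of colength $h$ in $\prod k[[u_i]]$.

Let $C$ be a curve with $r$ disjoint smooth sections and coordinates $u_i$ modulo $u_i^N$. For $R\in\Sub$, let $C[R]$ be the curve
whose functions are the functions on $C$ with jet in $R$. Let $\Lambda$ be the disjoint union of $r$ projective lines, with affine
coordinates $u_i$ and marked at the origins. The curves $\Lambda[R]$ give a complex $\nu_{\Lambda[R]}$ on $\Sub$.

\begin{lem}\label{lem:product}
Let $C$ be a framed cover over a quasi-projective $k$-scheme $Y$, with coordinates $u_i$ modulo $u_i^N$ at the $P_i$, and let
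$R\in\Sub(Y)$. After pullback to an affine bundle over $Y$,
\[
\nu_{C[R]}\cong\nu_C\otimes\nu_{\Lambda[R]}.
\]
\end{lem}

\begin{proof}
By Jouanolou's device we may assume that $Y$ is affine. Lift $u_i$ to a function on the affine scheme $C\setminus f^{-1}(0)$. Choose an
affine neighborhood $U_i$ of $P_i$, missing the other $P_j$, on which this function is \'etale and vanishes only on $P_i$. With
$U=\coprod U_i$, we get \'etale maps $C[R]\leftarrow U[R]\to\Lambda[R]$. The first is an isomorphism over $f^{-1}(\infty)$.

Embed $C$ and $\Lambda[R]$ in projective spaces by line bundles with no $H^1$. The corresponding open parts of Hilbert schemes are smooth
over $\fU$. Applying Jouanolou's device to their product and multiplying by an affine space, we find an affine scheme $S$, smooth over
$\fU\times_W\fU$, and a closed immersion $Y\to S_k$ classifying $(C,\Lambda[R])$.

Over an infinitesimal neighborhood of $Y$ in $S$, the deformation of $\Lambda[R]$ induces one of $U[R]$. The deformation of $C$ induces one
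of $C\setminus f^{-1}(\infty)$. Both induce deformations of $U\setminus\bigcup P_i$. This scheme is smooth and affine over $Y$, so the two are
isomorphic, compatibly as the neighborhood grows. Gluing gives a formal deformation of $C[R]$. An ample line bundle lifts to it, so it is a
curve over the spectrum $\widehat S$ of the completion of $S$ along $Y$.

Near its singular points, this deformation is that of $C\sqcup\Lambda[R]$. Hence it is versal at each closed point of $Y$, and it is smooth
exactly where both curves given by $S$ are smooth. By Lemma \ref{lem:versal} and regular base change, $\nu_{C[R]}$ is the pullback to $Y$ of
$\Psi(j_!\boxtimes j_!)=\nu\boxtimes\nu$.
\end{proof}

The next proposition is the local cancellation. Put
\[
I:=\{(R,\gamma)\in\Sub\times J\mid\gamma\in R\},
\]
and let $\cV$ be the direct image with compact supports of $\nu_{\Lambda[R]}$ under $I\to J$.

\begin{prop}\label{prop:vanish}
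We have $\RG(J,\cV)=0$ and $\cV\in D^{\le(2n+3)h}$.
\end{prop}

\begin{proof}
Smooth curves with $\chi(\cO)=r-h$ form a stack of dimension $3(h-r)$, and $\Aut(\Lambda[R])$ has dimension at most $3r$. Since $\Psi$ preserves
the support condition, $\nu_{\Lambda[R]}\in D^{\le3h}$. A point of the fiber of $I$ over $\gamma$ is a submodule of colength $h$ in a free module
of rank $n$ over $k[[\gamma]]$. The fiber therefore has dimension at most $nh$. This proves the second assertion.

For the first, consider the space $X$ of Section \ref{sec:framed} for degree $Nn$, type $N\be$, level $2(Nn-r+h)$ and a homogeneous $\ba$. At a
geometric point of $\pi^{-1}(0)$, formula \eqref{eq:vertex} shows that the normalization is $\Lambda$, with $t=u_i^{Ne_i}$ and $z_a=a_iu_i$ on the
$i$-th line. These functions embed $\Lambda$ away from $t=0,\infty$, so the curve is $\Lambda[R]$ for a subalgebra $R$ of colength $h$. In
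particular it is singular, in either characteristic. Conversely, $t$ and the $y_a$ are functions on $\Lambda[R]\setminus f^{-1}(\infty)$ for every
$R\in\Sub$, because they are divisible by $u_i^N$. We obtain a universal homeomorphism $\Sub\to\pi^{-1}(0)_k$.

The map $X\to\fU$ is smooth along this fiber. Indeed, polynomials of degree less than $Ne_i$ surject onto $k[u_i]/(u_i^N)$, so
$H^1(\Lambda[R],\cO(\sum(Ne_i-1)P_i))=0$. Hence $t$ extends, with prescribed leading terms, to every deformation of the pointed curve. The $y_a$
extend by \eqref{eq:H1}. Thus $\Psi j_!$ restricts to $\nu_{\Lambda[R]}$ on $\Sub$.

Apply Theorem \ref{thm:Ric} to the \emph{inverse} of the action \eqref{eq:action}. A point with a limit lies in $\pi^{-1}(0)$, where $j_!$ is zero.
So $\alpha_!\iota^*\Psi j_!=0$. Give $u_i$ the weight $1/e_i$. The limit of $R$ is the graded algebra $\ini(R)$ spanned by the parts of lowest
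weight of its elements. We conclude that
\begin{equation}\label{eq:cell}
\RG\bigl(\{R\mid\ini(R)=R_0\},\nu_{\Lambda[R]}\bigr)=0
\end{equation}
for every graded $R_0\in\Sub$.

Now $J$ consists of the elements whose part of lowest weight is $\gamma_0=(u_i^{e_i})_i$. If $\gamma_0\notin R_0$, then $I$ is empty over the set in
\eqref{eq:cell}. If $\gamma_0\in R_0$, it is a torsor under the vector bundle of elements of $R$ with only terms of weight greater than one. In both
cases its cohomology vanishes. Finally, stratify $\Sub$ by the Hilbert function of $\ini(R)$. On each stratum $\ini$ is a morphism, and we have just
shown that the cohomology of $I$ vanishes over each of its fibers. Hence $\RG(I,\nu_{\Lambda[R]})=0$.
\end{proof}

\section{Families having ``almost constant'' cohomology}

From now on $n\in\{p,p+1\}$. This section shows that jets of global covers are equidistributed in $J$.

\begin{lem}\label{lem:conic}
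Let $A$ and $J$ be $k$-vector spaces on which $\GG_m$ acts with positive weights. Let $\cG\in\pD^{\le a}$ be an equivariant complex on $A\times J$.
Suppose that it is universally locally acyclic over $J$ outside a closed invariant subset $\Sigma$. Then $R^j\mathrm{pr}_{J!}\cG$ is constant for
$j>a+\dim\Sigma+1$, and for all $j$ if $\Sigma$ is empty.
\end{lem}

\begin{proof}
Let $\overline A$ be the weighted projective stack $[((\AA^1\times A)\setminus0)/\GG_m]$. It contains $A$ as the locus where the coordinate $\lambda$ of
$\AA^1$ is nonzero. Let $\overline\cG$ be the extension by zero of $\cG$ to $\overline A\times J$. Since the weights are positive, the action on $J$ extends
to $\lambda=0$, and we have a morphism
\[
\phi\colon((\AA^1\times A)\setminus0)\times J\to A\times J,\qquad(\lambda,x,\gamma)\mapsto(x,\lambda\cdot\gamma).
\]
By equivariance, the pullback of $\overline\cG$ to the source is $\phi^*\cG$ tensored with the extension by zero of $\QQ_\ell$ from $\lambda\ne0$. Outside
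$\phi^{-1}\Sigma$, the first factor is universally locally acyclic over $\AA^1\times J$. The second comes from a sheaf on $\AA^1\times J$ that is universally
locally acyclic over $J$. Hence $\overline\cG$ is universally locally acyclic over $J$ outside $[\phi^{-1}\Sigma/\GG_m]$. The fibers of this set over $J$ have
dimension at most $\dim\Sigma$.

Take any trait mapping to $J$. Both fibers of $\overline\cG$ lie in $\pD^{\le a}$, so its vanishing cycles do too. By \eqref{eq:perv}, their cohomology lies in
degrees at most $a+\dim\Sigma$. As $\overline A$ is proper, all specialization maps of $R^j\mathrm{pr}_{J!}\cG$ are bijective in the stated range. So this sheaf is
lisse. Its pullbacks to $\AA^1\times J$ by the action and by the projection are isomorphic over $\GG_m\times J$, hence everywhere. Restricting to $\lambda=0$ shows
that it is constant.
\end{proof}

Let $\cN$ be the $k$-stack of separable framed covers of level $b$ and type $\be$, with coordinates $u_i$ modulo $u_i^N$ lifting the $\xi_i$. Expanding $\tau$ gives
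\[
\ev\colon\cN\to J.
\]
By a \emph{condition of size $h$} we mean a substack $\Omega\subset\cN$ defined by prescribing the multiset of the nonzero $\delta_x$, with sum at most $h$, and possibly
requiring that the cover be smooth over $t=0$ with given ramification indices. It is locally closed by Lemma \ref{lem:delta}.

\begin{prop}\label{prop:equi}
If $\Omega$ is a condition of size $h$, then $R^j\ev_!(\nu|_\Omega)$ is constant on $J$ for
\[
j>\tfrac32b+2nN+nh+1.
\]
\end{prop}

\begin{proof}
Choose a homogeneous $\ba$, which we take to be a singleton if $\be$ is $(p)$ or $(p,1)$. For the other types, $X$ has no inseparable points by Lemma \ref{lem:insep}. Let $X'$
be obtained from $X$ by adding the coordinates $u_i$. We can write $u_i$ as a power series in $a_i/z_a$, or in $\tau$. This identifies $X'$ with $X\times\AA^{r(N-2)}$, with positive
weights on the second factor. Putting $A'=A\times\AA^{r(N-2)}$, we get a proper equivariant map $X'_k\to A'_k\times J$. The separable part of $X'_k$ is an affine bundle over $\cN$,
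say of rank $s$. Let $\cF$ be the pullback of $\nu|_\Omega$, extended by zero to $X'_k$. It is equivariant. Let $\cG$ be its direct image on $A'_k\times J$.

We claim that $\cF$ is universally locally acyclic over $J$ near each separable closed point $x'$. Regard $J$ as an affine space over $W$, and let $S$ be the fiber of $X'$ over a
$W$-point lifting $\ev(x')$. By Lemma \ref{lem:def}(2), the formal neighborhood of $x'$ is formally smooth over $J\times\prod_{x\ne\infty}\Def_x$. It is therefore isomorphic, over this
product, to the formal neighborhood of $x'$ in $S\times J$. Both the smoothness of the curve and the condition $\Omega$ depend only on the point of $\prod_{x\ne\infty}\Def_x$. So they
correspond to loci pulled back from $S$. By Artin approximation \cite{Art}, there is an \'etale local isomorphism over $J$ with the same property. Since $\nu=\Psi j_!$ near $x'$, the complex
$\cF$ is \'etale locally pulled back from $S_k$. This proves the claim.

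Thus $\cG$ is universally locally acyclic over $J$ outside the image $\Sigma$ of the inseparable locus. If $\Sigma$ is empty, Lemma \ref{lem:conic} finishes the proof. Otherwise $\ba$ is a
singleton. Put $d=d_X+r(N-2)$. The jet depends only on the normalization with its coordinates, so Lemma \ref{lem:small} gives $\dim\Sigma\le d-b/2$. We have $\cF\in\pD^{\le d}$. Over a point of
$A'$, the covers satisfying $\Omega$ are subsheaves of colength at most $h$ in one normalization, so they form a family of dimension at most $nh$. Hence $\cG\in\pD^{\le d+nh}$. Lemma
\ref{lem:conic} gives constancy in degrees above $2d-b/2+nh+1$. Passing to $\cN$ lowers degrees by $2s$, and $d-s\le b+nN$.
\end{proof}

\section{Comparison of the two characteristics}

Let $Z_h\subset\cM_{b,\be,k}$ be the locus of separable covers with $\delta=h$. The following bound lies far below twice its dimension when $h$ is small.

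\begin{prop}\label{prop:shallow}
For $h\ge1$, we have $\RG(Z_h,\nu)\in D^{\le3b/2+\kappa h}$.
\end{prop}

\begin{proof}
An upper bound on degrees can be checked on the strata of a stratification. It can also be checked after pullback along a universal homeomorphism, a finite locally free surjection or an
affine bundle.

By Lemma \ref{lem:delta}, we may work with covers given together with their normalizations. Stratify by the multiset of the nonzero $\delta_x$, and let $h_1$ be one of its members. Marking a
point $x\in\AA^1$ with $\delta_x=h_1$ is a finite \'etale cover, up to universal homeomorphism. It suffices to treat each fixed $x\in\AA^1(k)$, at the cost of adding $2$ to the bound. Change the
coordinate of $\PP^1$ so that $x$ becomes $\infty$ and the old $\infty$ becomes $0$.

Let $C'$ be obtained by normalizing the cover over $\infty$ only. It has level $b-2h_1$. Stratify by its ramification indices $\be'$ over $\infty$. Add a framing and coordinates modulo $u_i^N$,
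where $N=2nh_1$. We use $J$, $\Sub$ and $\cV$ for the data $\be'$, $N$, $h_1$. The remaining requirements on $C'$ form a condition $\Omega$ of size $h$. The original curve is $C'[R]$ for a unique
$R\in\Sub$, and the map to $\PP^1$ descends to $C'[R]$ exactly when the jet of $\tau$ lies in $R$. So we are reduced to the stack
\[
Y=\{(C',R)\in\Omega\times\Sub\mid\ev(C')\in R\}
\]
with the complex $\nu_{C'[R]}$.

By Proposition \ref{prop:proper}, $Y$ has a quasi-projective affine bundle. Lemma \ref{lem:product} and the K\"unneth formula over $J$ now give
\[
\RG(Y,\nu_{C'[R]})\cong\RG(J,\cV\otimes\cL),\qquad\cL:=R\ev_!(\nu|_\Omega).
\]
By Proposition \ref{prop:equi}, the cohomology sheaves of $\cL$ are constant in degrees above $3b/2+\kappa h$. By Proposition \ref{prop:vanish}, these sheaves contribute nothing. The others contribute
in degrees at most $3b/2+\kappa h+(2n+3)h+2\dim J$, and $\dim J\le2n^2h$.
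\end{proof}

\begin{thm}\label{thm:comparison}
There is $\epsilon>0$ such that, for large $b$ and $j>(2-\epsilon)b$, the specialization map
$H^j_c(\cH_{b,\be,k},\QQ_\ell)\to H^j_c(\cH_{b,\be,\bar\eta},\QQ_\ell)$ is bijective for every $\be$. The same holds for $\cH_b$.
\end{thm}

\begin{proof}
Since $\cH_{b,\be}$ is smooth, $\Psi j_!=\QQ_\ell$ on it. By Corollary \ref{cor:cone}(1), the cone of the specialization map is $\RG(Z_{\ge1},\Psi j_!)$. Take $\kappa\ge1$ as in Proposition
\ref{prop:shallow} and put $h_0=\lfloor b/4\kappa\rfloor$. Then $Z_{\ge1}$ is the union of $Z_{\ge h_0}$ and the $Z_h$ with $1\le h<h_0$. The first piece contributes in degrees at most $2b-h_0$, by
Corollary \ref{cor:cone}(2). On the others $\Psi j_!=\nu$ by Lemma \ref{lem:versal}, and they contribute in degrees at most $7b/4$. This bounds the cone for $\cH_{b,\be}$. These stacks stratify $\cH_b$ over
$W$ up to universal homeomorphism, so the cone for $\cH_b$ satisfies the same bound.
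\end{proof}

\section{Global mass formulas}

To pass to point counts, we need to bound the cohomology in the remaining degrees. We use the following result of Wan and Zhang \cite[\S1.1]{WZ}: if a closed subset of $\AA^m_k$ is defined by equations of degree
at most $d$, then the sum of its compactly supported Betti numbers is less than $3(24d+12)^m$.

Let $b>2n$. For a splitting type $\cE=\cO\oplus\bigoplus_{i=1}^{n-1}\cO(-m_i)$ of level $b$, let $U_\cE$ be the variety of algebra structures on $\cE$, with the given unit, whose spectrum is smooth. Its coordinates
are the at most $\kappa b$ coefficients of the structure constants.

\begin{lem}\label{lem:betti}
Let $Y\to\cH_{b,k}$ be representable. Suppose that its pullback to each $U_\cE$ is the difference of two closed subsets of $U_\cE\times\AA^{m}$, with $m\le\kappa b$, defined by equations of degree at most $\kappa$.
Then $\sum_j\dim H^j_c(Y,\QQ_\ell)\le\kappa^b$.
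\end{lem}

\begin{proof}
Associativity is expressed by quadratic equations. We now express smoothness. The affine cone over $C$ is the surface in $\AA^{n+1}$ given by the multiplication table, with coordinates $t_0,t_1,x_1,\dots,x_{n-1}$. The
minors of size $n-1$ of its Jacobian matrix define a map $\phi\colon\bigoplus\cE(-d_\alpha)\to\cE$ with $|d_\alpha|\le\kappa b$. Its coefficients have degree at most $\kappa$ in the structure constants, and it is
surjective exactly when $C$ is smooth. In that case the summands of its kernel have degree at least $-\kappa b$. So $H^0(\phi(m'))$ is surjective for some $m'\le\kappa b$ depending only on $\cE$. Therefore the algebra
structures together with preimages of $t_0^{m'}$ and $t_1^{m'}$ form an affine bundle over $U_\cE$. It is defined by equations of degree at most $\kappa$ in at most $\kappa b$ variables.

The bound of Wan and Zhang thus gives $\kappa^b$ for the pullback of $Y$ to $U_\cE$. The corresponding stratum of $Y$ is the quotient of this pullback by the group $G$ of automorphisms of $\cE$ fixing the unit. This group is
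an extension of a product of general linear groups, of total rank $n-1$, by a unipotent group. The quotient is a Deligne--Mumford stack, so its cohomology lies in degrees between $0$ and $\kappa b$. The Leray spectral sequence
over $BG$ therefore multiplies the bound by at most $b^\kappa$. There are at most $b^\kappa$ splitting types.
\end{proof}

The lemma applies to $\cH_{b,\be}$, since the type is a fixed locally closed condition on the structure constants of the fiber over $\infty$. Below, points of stacks are counted with the weight $1/|\Aut|$.

\begin{lem}\label{lem:nosimple}
The covers in $\cH_b$ whose discriminant has no simple zero form a locus of dimension at most $2b/3$, in characteristic $p$ or $0$. It has at most $\kappa^bq^{2b/3+1}$ points over $\FF_q$.
\end{lem}

\begin{proof}
At a point with different exponent $d$, the coefficient of $u^i$ in $f$ vanishes whenever $1\le i\le d$ and $p\nmid i$ (compare \cite[Proposition 4.4]{Yas}). Consider a branch point with discriminant exponent $d_x\ge2$ and with
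$s$ ramification points above it. Marking these points adds $s$ parameters. They impose at least $d_x-\lfloor d_x/p\rfloor$ vanishing conditions, and $s-1$ conditions for lying in one fiber. By Lemma \ref{lem:def}(2), all these
conditions, at all branch points, are independent. Since $p\ge3$, we have $d_x-\lfloor d_x/p\rfloor-1\ge d_x/3$. So the codimension is at least $b/3$.

Over $\FF_q$, the discriminant of such a cover equals $g_1^2g_2^3$ for binary forms $g_1,g_2$. For fixed degrees of $g_1$ and $g_2$, the stack of covers with such a factorization has dimension at most $2b/3+1$, and Lemma
\ref{lem:betti} applies to it. The trace formula gives the bound.
\end{proof}

Let $\bm=(m_1,m_2,\dots)$ be indexed by the nontrivial conjugacy classes of $S_n$, with $m_1$ corresponding to transpositions. Let $\Conf_\bm$ be the space of configurations in $\AA^1$ with $m_i$ points of color $i$. We shall use
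the following theorem.

\begin{thm}[{Landesman--Levy \cite[Theorem 1.4.6 and Section 10]{LL}}]\label{thm:LL}
Let $H$ be the space of complex covers of degree $n$ with monodromy group $S_n$, with $m_i$ branch points of the $i$-th class in $\AA^1$, and of type $\be$ over $\infty$. Suppose that the resulting level is even. Then
$H_i(H,\QQ)\to H_i(\Conf_\bm(\CC),\QQ)$ is bijective whenever $m_1>\kappa(i+1)$.
\end{thm}

The cited theorem gives this for each component of the pointed Hurwitz space, with constants independent of $m_2,m_3,\dots$. It passes to each component of $H$ by transfer. For large $m_1$, the space $H$ is connected; see also \cite{Kul}.

\begin{thm}\label{thm:count}
There are $\epsilon>0$ and $q_0$ such that, for every power $q\ge q_0$ of $p$ and even $b$, the number of extensions counted by $N_n(b)$ that have geometric ramification indices $\be$ over $\infty$ is
\begin{equation}\label{eq:type}
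\frac{q^{r-n}}{M_n(q^{-1})}\,c_n(q)\,q^b+O_q(q^{(1-\epsilon)b}).
\end{equation}
In particular $N_n(b)=c_n(q)q^b+O_q(q^{(1-\epsilon)b})$.
\end{thm}

\begin{proof}
Let $b$ be large and put $m=\lfloor(2-\epsilon_0)b\rfloor$ for a small $\epsilon_0>0$. We write $\approx$ for equality up to $\kappa^bq^{m/2+1}$. Our stacks are defined over $\ZZ_p$. Fix an element of the Galois group of $\QQ_p$ lifting the
geometric Frobenius of $\FF_q$. The \emph{upper trace} of a stack will mean the alternating sum of the traces of this element on $H^j_c$ for $j>m$. By Lemma \ref{lem:betti}, Deligne's bound on weights and Theorem \ref{thm:comparison},
\begin{equation}\label{eq:upper}
\#\cH_{b,\be}(\FF_q)\approx\text{the upper trace of }\cH_{b,\be,\bar\eta}.
\end{equation}

A subgroup of $S_n$ containing a $p$-cycle and a transposition is $S_n$, or a conjugate of $S_p$. So the geometric monodromy group $G$ of a cover is of one of four kinds:
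\begin{enumerate}
\item[(a)] $p\nmid|G|$;
\item[(b)] $G=S_n$;
\item[(c)] $n=p+1$ and $G=S_p$ fixes a sheet;
\item[(d)] $p\mid|G|$ and $G$ contains no transposition.
\end{enumerate}
Stratify $\cH_{b,\be,\bar\eta}$ by $G$ and $\bm$. There are at most $b^\kappa$ strata. Each has the rational cohomology of a finite \'etale cover of $\Conf_\bm$, of degree at most $\kappa^b$ over the uncolored configuration space. The latter has the
homotopy type of a complex with at most $2^b$ cells. So each stratum has total Betti number at most $\kappa^b$.

The Hurwitz spaces of kind (a) extend to finite \'etale covers of $\Conf_\bm$ over $\ZZ_p$, whose special fibers parametrize the covers of kind (a) in characteristic $p$. Such covers of $\Conf_\bm$, including $\Conf_\bm$ itself, have the same cohomology
on both fibers \cite[Proposition 7.7]{EVW}. Hence the upper traces of kind (a) add up, within $\approx$, to the number of $\FF_q$-points of kind (a).

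For kind (b), the cohomology in degrees above $m$ is that of $\Conf_\bm$. Indeed, both vanish unless $2\sum m_i>m$. In that case $m_1\ge2\sum m_i-b>m-b$, and Theorem \ref{thm:LL} with Poincar\'e duality applies if $\epsilon_0$ is small. Kind (c) is kind (b)
in degree $p$. By Lemma \ref{lem:nosimple}, kind (d) has no cohomology in degrees above $m$, and its number of $\FF_q$-points is $\approx0$.

In all cases, the eigenvalues on $H_c^{m+1}$ of a stratum have absolute value at most $q^{(m+1)/2}$. In the spectral sequence of the stratification, the upper trace fails to be additive only by traces on subquotients of these groups. So it is additive up to
$\approx$. We now cancel kind (a) from both sides of \eqref{eq:upper}. For $n=p+1$ we also cancel kind (c), using the case $n=p$. The result is
\[
\#\{\FF_q\text{-points of kind (b)}\}\approx\sum_\bm\#\Conf_\bm(\FF_q),
\]
where $\bm$ runs over the tuples contributing $b-n+r$ to the discriminant. The right side is the coefficient of $T^{b-n+r}$ in
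\[
\prod_{v\ne\infty}M_n(T^{\deg v})=\frac1{1-qT}\prod_{v\ne\infty}(1-T^{\deg v})M_n(T^{\deg v}).
\]
Since $M_n(T)=1+T+O(T^2)$, the last product converges for $|T|<q^{-1/2}$. So the coefficient is the main term of \eqref{eq:type}, up to $O_q(q^{2b/3})$.

Covers of kind (b) have no automorphisms. An $S_n$-extension that is not of kind (b) has no simple branch point, because a proper normal subgroup of $S_n$ contains no transposition. Lemma \ref{lem:nosimple} disposes of these. Taking
$q_0=\kappa^{4/\epsilon_0}$ and $\epsilon=\epsilon_0/4$ gives \eqref{eq:type}. Finally, $\sum_\be q^{r-n}=M_n(q^{-1})$.
\end{proof}

\begin{thm}\label{thm:local}
There are $\epsilon>0$ and $q_0$ such that, for every power $q\ge q_0$ of $p$, every wildly ramified \'etale algebra $E$ of degree $n$ over $\FF_q(\!(\tau)\!)$ and even $b$,
\[
N_n(b,E)=\frac{q^{-\bd_E}}{|\Aut(E)|\,M_n(q^{-1})}\,c_n(q)\,q^b+O_{q,E}(q^{(1-\epsilon)b}).
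\]
\end{thm}

\begin{proof}
The algebra $E$ is a totally ramified extension $E_1$ of degree $p$, multiplied by $\FF_q(\!(\tau)\!)$ if $n=p+1$. So $\be$ is $(p)$ or $(p,1)$. Take $N=pl$ with $l>\bd_E+1$. By \cite[Corollary 4.10]{Yas}, whether a series
$\tau=\gamma(u)=u^p+\cdots$ defines $E_1$ depends only on $\gamma$ modulo $u^N$. Let $J_E\subset J(\FF_q)$ be the set of jets whose first component defines $E_1$.

We compute its size by Serre's change of variables \cite{Ser78}. Send a uniformizer $u$ of $E_1$ with $\tau/u^p\equiv1$ to the expansion $\gamma$ of $\tau$ in $u$. The fibers of this map are free $\Aut(E)$-orbits. For large $i$, it sends
the ball $u+O(u^i)$, of relative measure $q^{2-i}$, bijectively to the ball $\gamma+O(u^{i+\bd_E})$, of relative measure $q^{p+1-i-\bd_E}$. Hence
\begin{equation}\label{eq:prop}
\frac{|J_E|}{|J(\FF_q)|}=\frac{q^{p-1-\bd_E}}{|\Aut(E)|}.
\end{equation}

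Apply Proposition \ref{prop:equi} to the condition $\delta=0$, on which $\nu=\QQ_\ell$. The sheaves $R^j\ev_!\QQ_\ell$ are geometrically constant for $j>3b/2+O_E(1)$. So Frobenius has the same trace on their stalks at all points of $J(\FF_q)$. A point
of $\ev^{-1}(\gamma)$ is a cover with an isomorphism from $f_*\cO_C/\tau^l$ to a fixed algebra. Such isomorphisms are given by cubic equations in $n^2l$ variables, so Lemma \ref{lem:betti} applies once $b\ge l$. Thus all these fibers have the same number of
$\FF_q$-points, up to $O_{q,E}(\kappa^bq^{3b/4})$.

Every cover of type $\be$ over $\FF_q$ has the same number of systems of coordinates. Hence, up to this error, the proportion of $\cH_{b,\be}(\FF_q)$ with completion $E$ is \eqref{eq:prop}. Kind (a) does not occur for this type, and kind (d) is negligible.
For $n=p+1$, kind (c) has the same proportion by the case $n=p$. So kind (b) has this proportion too. Multiplying \eqref{eq:type} by \eqref{eq:prop}, with $r-n=1-p$, proves the theorem.
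\end{proof}

\begin{rem}\label{rem:limit}
The hypothesis on $n$ enters Theorem \ref{thm:comparison} only through Lemma \ref{lem:insep}. For $n\ge p+2$, an inseparable cover may consist of a Frobenius sheet and a separable component carrying almost all of the genus. Such covers have bounded codimension
in the space of characteristic polynomials, and Lemma \ref{lem:small} fails. Proposition \ref{prop:vanish} holds in every degree, so extending our argument to all $n$ would require controlling the contribution of these covers. We leave this open.
\end{rem}

\end{document}
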